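\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hs}{\dot H^s_x}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The critical norm conjecture for the defocusing NLS]
{Defocusing NLS: \\ the critical norm conjecture without symmetry}
\author{Claude}
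\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a solution of $iu_t+\Delta u=|u|^pu$ on $\R^d$ which remains bounded
in the critical space $\dot H^{s_c}_x$ is global and scatters, for all $d\geq1$ and
$p\geq 4/d$ such that $p$ is an even integer or $s_c<1+p$. This settles a conjecture
of Killip and Visan completely for $d\leq7$, and under their smoothness condition on
the nonlinearity for $d\geq8$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta u=F(u),\qquad F(u)=|u|^pu,
\end{equation}
on $\R^d$, with $d\geq1$ and $p\geq\frac4d$. The rescaling
$u\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$ preserves the equation and the
$\dot H^{s_c}_x$ norm, where $s_c:=\frac d2-\frac2p$.

\begin{definition}[Solution]
A \emph{solution} on an interval $I$ is a function that belongs to
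$C_t\dot H^{s_c}_x\cap L^{p(d+2)/2}_{t,x}$ on compact subintervals of $I$ and satisfies
\[
u(t)=e^{i(t-t_0)\Delta}u(t_0)-i\int_{t_0}^te^{i(t-\tau)\Delta}F(u(\tau))\,d\tau
\qquad (t,t_0\in I).
\]
It has \emph{maximal lifespan} if it has no extension to a larger interval, and it is
\emph{global} if $I=\R$. Its \emph{scattering size} is
$S_I(u):=\int_I\int_{\R^d}|u|^{p(d+2)/2}\,dx\,dt$.
\end{definition}

Killip and Visan formulated what is now called the critical norm conjecture.

\begin{conjecture}[\cite{KV}]\label{C:conj}
Let $d\geq1$ and $p\geq\frac4d$. Every maximal-lifespan solution
$u\in L^\infty_t\dot H^{s_c}_x$ is global, and $S_\R(u)$ is bounded in terms of
$\|u\|_{L^\infty_t\dot H^{s_c}_x}$ alone.
\end{conjecture}

For $s_c=0$ and $s_c=1$ the hypothesis follows from a conservation law. The case
$s_c=0$ is due to Dodson \cite{Dodson}. The case $s_c=1$ is due to
Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}, Ryckman--Visan \cite{RV}, and
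Visan \cite{Visan}, following the radial work of Bourgain \cite{Bourgain}. In general
the hypothesis cannot be dropped, since some energy-supercritical defocusing equations
have smooth solutions that blow up \cite{MRRS}.

At other regularities, the following is known for general data. The case $s_c=\frac12$
was treated by Kenig and Merle \cite{KM2} for $d=3$, by Murphy \cite{M2} for $d\geq4$,
and by Yu \cite{Yu} for $d=2$. Parts of the range $\frac12<s_c<1$ with $d\geq3$ were
obtained in \cite{M1} (see also \cite{XF}), and Gao and Zhao \cite{GZ} covered this
range for $d\geq5$. In the energy-supercritical regime, \cite{KV} treats $d\geq5$ when
$p=2$ or when $s_c$ lies in a subinterval of $(1,\frac32)$. It also asserts that its
methods extend to the other energy-supercritical powers obeying \eqref{smooth} below in
those dimensions; see also \cite{LL}. For $d=4$, the range $1<s_c\leq\frac32$ is covered by
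\cite{MMZ,DMMZ}. More is known for radial solutions: see \cite{M3} for $d=3$,
\cite{GMY} for $d\geq4$ with $0<s_c<\frac12$, and \cite{LZ} for $d=4$ with
$s_c>\frac32$.

We assume only the condition under which local solutions are constructed in \cite{KV}:
\begin{equation}\label{smooth}
p\text{ is an even integer}\quad\text{or}\quad s_c<1+p.
\end{equation}
The second alternative reads $2p^2-(d-2)p+4>0$. It holds automatically if $d\leq7$ or
if $s_c\leq1$.

\begin{theorem}[Spacetime bounds]\label{T:main}
Let $d\geq1$ and $p\geq\frac4d$ satisfy \eqref{smooth}, and let
$u\in L^\infty_t\dot H^{s_c}_x$ be a maximal-lifespan solution to \eqref{nls}. Then $u$
is global,
\[
S_\R(u)\leq C\bigl(\|u\|_{L^\infty_t\dot H^{s_c}_x}\bigr),
\]
and $e^{-it\Delta}u(t)$ converges in $\dot H^{s_c}_x$ as $t\to\pm\infty$. In
particular, Conjecture~\ref{C:conj} holds in full for $1\leq d\leq7$.
\end{theorem}

To our knowledge, no nonradial result was available for $d=3$ with $s_c>1$, for $d=4$
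with $s_c>\frac32$, for $d=2$ with $s_c>\frac12$, or for $0<s_c<\frac12$ in any
dimension. We do not treat the powers excluded by \eqref{smooth}. Some such restriction
is needed even for local existence: if $p$ is not even and $s_c\geq p+\frac72$, there
are data in $C_c^\infty$ with no solution in $C([0,T];H^{s_c}_x)$ for any $T>0$
\cite{PT}.

For $s_c\in\{0,1\}$, Theorem~\ref{T:main} is the content of the papers cited above,
and we do not reprove it. From now on $s:=s_c\notin\{0,1\}$, and
\[
q:=\tfrac{p(d+2)}2,\qquad q_c:=\tfrac{dp}2,\qquad r:=\tfrac{2(d+2)}d,\qquad
\theta:=\tfrac4{dp}\in(0,1).
\]
Thus $\Hs\subset L^{q_c}_x$, $2<r<q$, and $\frac1{r'}=\frac1r+\frac pq$.

\subsection{Outline of the proof of Theorem~\ref{T:main}}

We use the method of minimal counterexamples \cite{Bourgain,Keraani,KM1}. Let $L(E)$ be
the supremum of $S_I(u)$ over all solutions with $\|u\|_{L^\infty_t\Hs}\leq E$, and let
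$E_c:=\sup\{E:L(E)<\infty\}$. Section~\ref{S:local} shows that $E_c>0$ and that it is
enough to prove $E_c=\infty$.

\begin{definition}[Critical solution]
Suppose $E_c<\infty$. A solution on an open interval $I$ is \emph{critical} if
$\|u\|_{L^\infty_t\Hs}\leq E_c$ and its scattering size is infinite near both ends of
$I$.
\end{definition}

\begin{theorem}[Reduction to almost periodic solutions]\label{T:reduct}
If $E_c<\infty$, then critical solutions exist. For each of them there are functions
$\lambda:I\to(0,\infty)$ and $x:I\to\R^d$ with the following properties, uniformly in
$t\in I$.

{\rm(a)} $S_{[t-\lambda(t)^2,t+\lambda(t)^2]}(u)=1$, the function $\lambda^2$ is
$1$-Lipschitz, and $|x(t')-x(t)|\lesssim\lambda(t)$ for $|t'-t|\leq\lambda(t)^2$.
Moreover, $\|u(t)\|_{L^{q_c}(|x-x(t)|\leq\lambda(t))}\gtrsim1$.

{\rm(b)} For each $\eps>0$ and all sufficiently large $R$,
\[
\|u(t)\|_{L^{q_c}(|x-x(t)|\geq R\lambda(t))}+\|P_{\leq 1/(R\lambda(t))}u(t)\|_{q_c}
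+\|u\|_{L^q_{t',x}(|t'-t|\leq\lambda(t)^2/R)}\leq\eps.
\]
If $s<1$, then also $\|P_{>R/\lambda(t)}u(t)\|_{\Hs}\leq\eps$.

{\rm(c)} $e^{-it\Delta}u(t)\wto0$ in $\Hs$ at both ends of $I$. Hence, as weak limits,
\begin{equation}\label{nowaste}
u(t)=i\int_t^{\sup I}e^{i(t-\tau)\Delta}F(u(\tau))\,d\tau
=-i\int_{\inf I}^te^{i(t-\tau)\Delta}F(u(\tau))\,d\tau.
\end{equation}
\end{theorem}

Such statements are familiar, and the no-waste formulae \eqref{nowaste} go back to
\cite{TVZ}. The usual proofs rely on a stability theory adapted to particular
exponents. To cover all exponents at once, we give a proof based on weak limits.

\begin{theorem}[Four scenarios for blowup]\label{T:enemies}
If $E_c<\infty$, then there is a critical solution of one of the following types.
\begin{itemize}
\item[I.] (Finite-time blowup) $T:=\sup I<\infty$. If $s<1$, then also
$\lambda(t)^2\sim T-t$ as $t\to T$.
\item[II.] (Global energy-supercritical solution) $s>1$, $I=\R$, and $\lambda\leq1$.
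\item[III.] (High-to-low cascade) $s<1$, $I=\R$, $\lambda\geq1$, and $\lambda$ is
unbounded.
\item[IV.] (Soliton) $s<1$, $I=\R$, and $1\leq\lambda\lesssim1$.
\end{itemize}
\end{theorem}

Scenario I is excluded by conservation of mass. Each of the other three needs a new
argument.

In scenario II we first prove additional decay, in the manner of \cite{KVfoc,KV}. For
$d\geq5$ the double Duhamel argument of those papers then gives finite mass. For $d=3,4$
its time integral diverges, and we obtain only $F(u)\in L^\infty_tL^1_x$. We then apply
the interaction Morawetz inequality of \cite{CKSTT0} to $u-e^{it\Delta}P_{\leq N}u(0)$.
The subtracted wave decays in time, by \eqref{nowaste}, and this forces the time
averages of $\|F(u)\|_1$ to decay. After finitely many repetitions the double Duhamel
integral converges. The closest precedent is the work of Su and Zhao \cite{SZ} on the
focusing energy-critical equation in $\R^3$. They couple a bound on $\|F(u)\|_1$ to a
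Morawetz estimate for $P_{>N}u$, using the same cancellations in the mass and momentum
sources.

In scenarios III and IV we prove that the energy is finite. For radial mass-critical
solutions this was done in \cite{KTV} by separating incoming from outgoing waves.
In place of radial decay, we use that $x(t)$ has bounded speed, together with a
Strichartz estimate outside a cone which does not see the forcing inside it.
Conservation of energy then excludes the cascade.

The soliton may have infinite mass. For $d\geq2$ we exclude it by a one-particle
Morawetz inequality whose weight is adapted to the path $x(t)$, $0\leq t\leq T$. The
weight is convex and has Laplacian $\gtrsim1$ along the whole path, yet its gradient is
only $O(T^{1/d})$. It is built by optimal transport. The idea of testing a stress tensor
against a transport potential comes from Serre's compensated integrability
\cite{Serre}.

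\section{Notation and useful lemmas}

\subsection{Some notation}
Implicit constants may depend on $d$ and $p$ and, once a critical solution is fixed, on
that solution. Fix a smooth radial $0\leq\varphi\leq1$, equal to $1$ for $|\xi|\leq1$
and to $0$ for $|\xi|\geq2$. Let $P_{\leq N}$ have symbol $\varphi(\xi/N)$, and put
$P_{>N}=1-P_{\leq N}$, $P_N=P_{\leq N}-P_{\leq N/2}$, $u_N=P_Nu$, and so on. Sums over
frequencies are dyadic. On a given time interval, we define
\begin{gather*}
\|u\|_X^2:=\sum_NN^{2s}\|u_N\|^2_{L^\infty_tL^2_x\cap L^r_{t,x}},\qquad
\|u\|_Y^r:=\sum_NN^{sr}\|u_N\|_{L^r_{t,x}}^r,\\
\|u\|_Z:=\sup_{N>0}N^{-2/p}\|u_N\|_{L^\infty}.
\end{gather*}
Then $\|u\|_Y+\|u\|_Z\lesssim\|u\|_X$. We write $\delta_hf(x)=f(x+h)-f(x)$ and
$d\omega(h)=|h|^{-d-2s}\,dh$. For $s<1$ we have the standard facts
\begin{equation}\label{diff}
\langle f,g\rangle_{\Hs}=c\int\langle\delta_hf,\delta_hg\rangle_{L^2}\,d\omega,\qquad
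\int\|\delta_hu\|_{L^r_{t,x}}^2\,d\omega\lesssim\|u\|_X^2.
\end{equation}

\subsection{Linear estimates}
The dispersive and Bernstein inequalities give
\begin{equation}\label{disp}
\|e^{it\Delta}P_{\leq N}f\|_{n'}\lesssim\min\{N^2,|t|^{-1}\}^{\frac dn-\frac d2}\|f\|_n,
\qquad 1\leq n\leq2.
\end{equation}
A pair $(a,b)$ is \emph{admissible} if $\frac2a+\frac db=\frac d2$, $a\geq2$, and
$2\leq b<\infty$. If $iv_t+\Delta v=G$, the Strichartz inequality \cite{KT} states that
$\|v\|_{L^a_tL^b_x}\lesssim\|v(t_0)\|_2+\|G\|_{L^{\tilde a'}_tL^{\tilde b'}_x}$ for any
two admissible pairs. If $v(t_0)\in L^2_x$ and $G\in L^{r'}_{t,x}$, then
\begin{equation}\label{mass}
\|v(t)\|_2^2=\|v(t_0)\|_2^2+2\Im\int_{t_0}^t\!\int G\bar v\,dx\,d\tau.
\end{equation}
Indeed, this holds for Schwartz data and forcing, and extends by the Strichartz
inequality. The Morawetz identities below extend in the same way to $v(t_0)\in H^1_x$
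and $G,\nabla G\in L^{r'}_{t,x}$. A solution to \eqref{nls} in $L^\infty_tL^2_x$ lies in
$L^2_{t,x}\cap L^q_{t,x}\subset L^r_{t,x}$ locally in time, so by \eqref{mass} its mass
is conserved.

\subsection{Basic harmonic analysis}
The first lemma is proved by Hedberg's argument \cite{Hedberg}.

\begin{lemma}[Refined Sobolev inequalities]\label{L:refined}
We have
\[
\|f\|_{q_c}\lesssim\|f\|_Z^{1-\theta}\|f\|_{\Hs}^\theta\qquad\text{and}\qquad
\|u\|_{L^q_{t,x}}\lesssim\|u\|_Z^{1-\theta}\|u\|_Y^\theta.
\]
\end{lemma}

\begin{proof}
With $g=\sup_NN^s|u_N|$, the supremum being dyadic,
\[
|u|\leq\sum_N\min\{N^{2/p}\|u\|_Z,N^{-s}g\}\lesssim\|u\|_Z^{1-\theta}g^\theta.
\]
Both claims follow, because $\theta q_c=2$ and $\theta q=r$.
\end{proof}

Using \eqref{smooth}, fix $\mu>s$, with $\mu<1+p$ unless $p$ is even. By Schur's test,
the operator
\[
(\cK x)_N:=\sum_M\min\{1,(M/N)^\mu\}x_M
\]
is bounded in the norms $\|N^\sigma x_N\|_{\ell^2}$ and $\|N^\sigma x_N\|_{\ell^\infty}$
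for $0<\sigma\leq s$. We use the following dyadic form of the classical composition
estimates; cf.\ \cite[Chapter~5]{RS}.

\begin{lemma}[Nonlinear estimate]\label{L:NL}
Let $1<m_1,m_2<\infty$ and $\frac1m=\frac1{m_1}+\frac p{m_2}\leq1$. Then
\[
\|P_NF(u)\|_m\lesssim\|u\|_{m_2}^p\sum_M\min\{1,(M/N)^\mu\}\|u_M\|_{m_1}.
\]
\end{lemma}

\begin{proof}
Rescale to $N=1$ and set $g=u_{\leq1}$. By H\"older's inequality,
$\|F(u)-F(g)\|_m\lesssim\|u\|_{m_2}^p\|u_{>1}\|_{m_1}$. It remains to treat $P_1F(g)$.

If $p$ is not even, let $k=\lceil p\rceil$ and let $T_\zeta$ be the Taylor polynomial of
degree $k$ of $F$ at $\zeta\in\C=\R^2$. The $k$th derivatives of $F$ are H\"older of
order $1+p-k$, so $|F(\zeta')-T_\zeta(\zeta')|\lesssim|\zeta'-\zeta|^{1+p}$. If $p$ is
even, take $k\geq\mu$ and $T_\zeta=F$. Fix $x$, and let $\pi(y)$ be the Taylor
polynomial of degree $k$ of $y\mapsto g(x+y)$. With $\cM$ the maximal operator, put
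$W=\cM\cM u(x)$ and $D_l=\sum_{M\leq1}M^l\cM u_M(x)$. Then
$|\nabla^lg(x+y)|\lesssim\langle y\rangle^d\min\{W,D_l\}$. Comparing both terms with
$F(\pi(y))$, we find
\[
\bigl|F(g(x+y))-T_{g(x)}(\pi(y))\bigr|
\lesssim\langle y\rangle^C\bigl(W^pD_{k+1}+D_1^{1+p}\bigr),
\]
where the last term is absent for even $p$. Otherwise $\mu<1+p$, and H\"older's
inequality gives $D_1^{1+p}\lesssim\sum_{M\leq1}M^\mu(\cM u_M)^{1+p}\lesssim W^pD_\mu$.
The kernel of $P_1$ annihilates polynomials, so $|P_1F(g)(x)|\lesssim W^pD_\mu$. Now
apply H\"older's inequality and the maximal theorem.
\end{proof}

\section{Local theory}\label{S:local}

A \emph{truncated solution} is a function $u\in C_t\Hs\cap L^q_{t,x}(\R\times\R^d)$ that
solves $iu_t+\Delta u=1_J(t)F(u)$ for some interval $J$, possibly empty. A solution on a
compact interval becomes a truncated solution when continued by the free flow.

\begin{lemma}[A priori bounds]\label{L:apriori}
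Let $u$ be a solution or a truncated solution on $I$, with $S_I(u)\leq A$, $A\geq1$, and
$\|u\|_{L^\infty_t\Hs}\leq E$. Then
\[
\|u\|_X^2+\sum_NN^{2s}\|P_NF(u)\|_{L^{r'}_{t,x}}^2\lesssim_AE^2,\qquad
\|u\|_Y^r\lesssim AE^r,
\]
and $e^{-it\Delta}u(t)$ converges in $\Hs$ at both ends of $I$. Moreover, there is
$\eta_0=\eta_0(d,p)>0$ such that
\begin{equation}\label{small}
\eta:=\inf_{t\in I}\|u(t)\|_{\Hs}\leq\eta_0\quad\implies\quad\|u\|_X\lesssim\eta.
\end{equation}
\end{lemma}

\begin{proof}
Work first on a compact interval containing $t_0$ on which
$\|u\|_{L^q_{t,x}}\leq\delta$. Let $x_N=\|u_N\|_{L^r_{t,x}}$ and $b_N=\|u_N(t_0)\|_2$.
The Strichartz inequality and Lemma~\ref{L:NL} give $x\leq Cb+C\delta^p\cK x$.
Interpolating between $L^2_{t,x}$ and $L^q_{t,x}$ shows that
$\sup_NN^\sigma x_N<\infty$ for some $\sigma\in(0,s)$. For small $\delta$ we may
therefore iterate, obtaining $x\leq C\sum_{j\geq0}(C\delta^p\cK)^jb$. Another
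application of the Strichartz inequality yields $\|u\|_X\lesssim\|u(t_0)\|_{\Hs}$.

The stated bounds follow by dividing $I$ into $O(A)$ intervals, since $\|u\|_Y^r$ is
additive in time. The convergence follows from the Strichartz inequality. Finally,
\eqref{small} follows by continuity, since $\|u\|_{L^q_{t,x}}\lesssim\|u\|_X$.
\end{proof}

We identify a free wave $e^{it\Delta}f$ with $f\in\Hs$. Let $L_tu$ be the free wave that
agrees with $u$ at time $t$. For a truncated solution, $t\mapsto L_tu$ is continuous on
$[-\infty,\infty]$.

\begin{lemma}[Weak limits]\label{L:weak}
Let $u_n$ be truncated solutions, with intervals $J_n$, that are bounded in
$L^\infty_t\Hs\cap L^q_{t,x}$. Along a subsequence, $J_n$ converges to an interval $J$,
and there is a truncated solution $u$ with interval $J$ such that $L_{t_n}u_n\wto L_tu$
whenever $t_n\to t$ in $[-\infty,\infty]$. We then write $u_n\wto u$.
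\end{lemma}

\begin{proof}
If $\hat\psi\in C_c^\infty(\R^d\setminus\{0\})$, then Lemma~\ref{L:apriori} gives
\[
|\langle L_tu_n-L_{t'}u_n,\psi\rangle|\leq
C_\psi\|e^{i\tau\Delta}\psi\|_{L^r([t',t]\times\R^d)}
\]
uniformly in $n$. The Arzel\`a--Ascoli theorem on $[-\infty,\infty]$ provides the limit
$u$. By Rellich's theorem we may assume $u_n\to u$ almost everywhere. Hence
$F(u_n)\wto F(u)$ in $L^{q/(p+1)}_{t,x}$, and $u$ obeys the Duhamel formula. By Fatou's
lemma $u\in X\cap L^q_{t,x}$. Lemma~\ref{L:NL} and the Strichartz inequality then give
$u\in C_t\Hs$.
\end{proof}

\begin{corollary}\label{C:crit}
We have $E_c>0$. If $E_c=\infty$, then Theorem~\ref{T:main} holds.
\end{corollary}

\begin{proof}
The first claim follows from \eqref{small}. By Lemma~\ref{L:apriori}, the second
requires only local existence for data $u_0\in\Hs$, which lets us continue past a finite
endpoint. Let $(p+2,b)$ be admissible. By \cite[Theorem~3.1]{KV}, which extends
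\cite{CW}, if $u_0\in H^s_x$ and
$\||\nabla|^se^{it\Delta}u_0\|_{L^{p+2}_tL^b_x(J\times\R^d)}$ is below a fixed
threshold, then a solution exists on the compact interval $J\ni0$, and its norm in
$L^\infty_t\Hs\cap L^q_{t,x}$ is $O(1+\|u_0\|_{\Hs})$. For $u_0\in\Hs$, apply this to
$P_{>1/n}u_0$ on a common interval and use Lemma~\ref{L:weak}.
\end{proof}

\section{Reduction to almost periodic solutions}

For the rest of the paper, suppose that $E_c<\infty$. Consider the group of maps
\[
(g_{t_0,x_0,\lambda}u)(t,x)=\lambda^{2/p}u(t_0+\lambda^2t,x_0+\lambda x).
\]
It preserves truncated solutions and the norms of $L^q_{t,x}$ and $Z$, and it preserves
the norm of $Y$ up to a constant. It acts unitarily on free waves, and $g_nz\wto0$ for
every free wave $z$ if $g_n\to\infty$, that is, if $g_n$ leaves every compact set. Two
sequences are \emph{orthogonal} if $g_n'g_n^{-1}\to\infty$. If the $g_n^j$ are pairwise
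orthogonal and $z_n$ are free waves with $g_n^jz_n\wto\phi^j$, we therefore have Bessel's
inequality
\begin{equation}\label{bessel}
\sum_j\|\phi^j\|_{\Hs}^2\leq\liminf_{n\to\infty}\|z_n\|_{\Hs}^2.
\end{equation}

\begin{proposition}[Palais--Smale condition]\label{P:PS}
Let $u_n$ be solutions on intervals $I_n\ni0$ with
$\limsup\|u_n\|_{L^\infty_t\Hs}\leq E_c$, whose scattering sizes on both sides of $t=0$
tend to infinity. After passing to a subsequence and applying spatial translations and
rescalings, there is a critical solution $U$ on an interval $I\ni0$ such that
\begin{itemize}
\item[(i)] $u_n\to U$ in $L^q_{t,x}\cap L^\infty_tL^{q_c}_x$ on compact subintervals of
$I$;
\item[(ii)] $\|L_0u_n-L_0U\|_Z\to0$;
\item[(iii)] if $s<1$, then $u_n(0)\to U(0)$ in $\Hs$.
\end{itemize}
\end{proposition}

\begin{proof}
We pass to subsequences freely. Let $z_n=L_0u_n$. For each integer $A\geq1$, let $v_n^A$
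be the truncation of $u_n$ to an interval $J_n^A$ that carries scattering size $A$ on
each side of $0$. Let $v_n^0=z_n$.

\emph{Step 1: decomposition.} Fix $0<\eta\leq\eta_0$. Selecting sequences one at a
time, we obtain pairwise orthogonal $g_n^1,\dots,g_n^k$ with the following property:
\begin{itemize}
\item[$(*)_\eta$] if, along a subsequence, $g_n$ is orthogonal to every $g_n^j$ and
$g_nz_n\wto\phi$, then $\|\phi\|_{\Hs}\leq\eta$.
\end{itemize}
The selection stops by \eqref{bessel}. By Lemma~\ref{L:weak}, we may assume that
$g_n^jv_n^A\wto U^{j,A}$ for all $j$ and $A$. We claim that
\begin{equation}\label{decomp}
\limsup_{n\to\infty}\|R_n\|_Z\lesssim\eta,\qquad
R_n:=v_n^A-\sum_{j\leq k}(g_n^j)^{-1}U^{j,A}.
\end{equation}
It suffices to bound $P_1(g_nR_n)(0,0)$ for an arbitrary sequence $g_n$. If $g_n$ is
orthogonal to $g_n^j$, the $j$th term of the sum contributes $o(1)$, because the set
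$\{L_tU^{j,A}\}$ is compact. If $g_n(g_n^j)^{-1}$ converges for some $j$, then this $j$
is unique, and the $j$th term cancels $v_n^A$ in the limit. In the remaining case $g_n$
is orthogonal to every $g_n^j$. Let $g_nv_n^A\wto W$. Then $g_nz_n\wto L_{t'}W$ for some
$t'\in[-\infty,\infty]$, so $(*)_\eta$ and \eqref{small} give $\|W\|_Z\lesssim\eta$.
This proves \eqref{decomp}.

\emph{Step 2: one profile is large.} Suppose that the norms
$\|U^{j,A}\|_{L^q_{t,x}}$ are bounded uniformly in $j$ and $A$. By \eqref{decomp} and
Lemmas~\ref{L:refined} and~\ref{L:apriori},
\[
A^{1/q}\leq C'+C\eta^{1-\theta}(A^{1/r}+C')^\theta,
\]
where $C'$ is independent of $A$, and $C$ is independent of $A$ and $\eta$. As
$\theta/r=1/q$, this fails for large $A$ if $\eta$ was chosen small. So, after
relabelling, $\sup_A\|U^{1,A}\|_{L^q_{t,x}}=\infty$. The free parts of $U^{1,A}$ have
bounded scattering size. Hence the definition of $E_c$ gives
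\begin{equation}\label{full}
\sup_A\sup_t\|U^{1,A}(t)\|_{\Hs}=E_c.
\end{equation}

\emph{Step 3: there is no other profile.} Suppose that $g_n$ is orthogonal to $g_n^1$
and $g_nz_n\wto\phi\neq0$. Fix $A$ and $t$, and let $g_nv_n^A\wto W$. By \eqref{small},
$\|L_{t'}W\|_{\Hs}\geq c>0$ for all $t'\in[-\infty,\infty]$, where $c$ depends only on
$\phi$. Choose $\tau_n$ so that $g_n^1L_{\tau_n}v_n^A=L_t(g_n^1v_n^A)$. Applying
\eqref{bessel} to $L_{\tau_n}v_n^A$ gives $\|U^{1,A}(t)\|_{\Hs}^2+c^2\leq E_c^2$. This
contradicts \eqref{full}.

Thus the single sequence $g_n^1$ satisfies $(*)_\eta$ for every $\eta>0$. By
\eqref{decomp} and Lemma~\ref{L:refined},
\[
g_n^1v_n^A\to U^{1,A}\quad\text{in }Z\cap L^q_{t,x}\cap L^\infty_tL^{q_c}_x(\R\times\R^d).
\]
The function $g_n^1v_n^1$ has scattering size at least $1$ on each side of the time
corresponding to $t=0$. By the convergence in $L^q_{t,x}$, this time stays bounded. We
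may therefore take $g_n^1$ to involve no time translation, and absorb it into $u_n$.
The limit $J^A$ of $J_n^A$ carries scattering size $A$ for $U^{1,A}$ on each side of
$0$, and $U^{1,A+1}=U^{1,A}$ on $J^A$. These functions define a critical solution $U$ on
$I=\bigcup_AJ^A$, and (i) and (ii) hold.

\emph{Step 4: proof of {\rm(iii)}.} Let $y_n=L_0u_n-L_0U$, so that $y_n\wto0$. Fix
$t\in I$. By \eqref{diff} and the symmetry $(x,h)\mapsto(x+h,-h)$,
\[
\Bigl|\int_0^t\langle F(u_n),y_n\rangle_{\Hs}\,d\tau\Bigr|\lesssim
\int\!\!\iint_{[0,t]\times\R^d}|u_n|^p\,|\delta_hu_n|\,|\delta_hy_n|\,dx\,d\tau\,d\omega.
\]
We claim that this tends to zero. As $|u_n|^p\to|U|^p$ in $L^{(d+2)/2}_{t,x}$, we may use
\eqref{diff} to replace $|u_n|^p$ by a bounded function supported in a compact set $K$,
with arbitrarily small error. It then suffices to show that
$\int\|\delta_hy_n\|_{L^2(K)}^2\,d\omega\to0$. The integrand is bounded, and it tends to
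zero pointwise by Rellich's theorem. The local smoothing estimate
$\|e^{it\Delta}f\|_{L^2(K)}\lesssim_K\|f\|_{H^{-1/2}}$ of \cite{CS} bounds it by
$C|h|^{\min\{2,2s+1\}}$ for $|h|\leq1$. Dominated convergence proves the claim.

Consequently
$\|y_n\|_{\Hs}^2=\langle u_n(t)-U(t),y_n(t)\rangle_{\Hs}+o(1)$, and so
\[
\limsup\|y_n\|_{\Hs}^2\leq\limsup\|u_n(t)-U(t)\|_{\Hs}^2\leq E_c^2-\|U(t)\|_{\Hs}^2.
\]
By \eqref{full}, the right side can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:reduct}]
Critical solutions exist by Proposition~\ref{P:PS} and the definition of $E_c$. Let $u$
be one. By \eqref{small}, $u(t)\neq0$ for all $t$. Hence the first identity in (a)
defines $\lambda(t)$ uniquely, and $\lambda(t)^2<\operatorname{dist}(t,\partial I)$.
Comparing nested intervals shows that $\lambda^2$ is $1$-Lipschitz. Let $x(t)$ maximize
$x\mapsto\|u(t)\|_{L^{q_c}(B(x,\lambda(t)))}$, and put
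$u^{[t]}=g_{t,x(t),\lambda(t)}u$.

Under convergence as in (i), the scale functions converge locally uniformly, and the
centers remain locally bounded. Thus, when Proposition~\ref{P:PS} is applied to a
sequence $u^{[t_n]}$, the translations and rescalings stay in a compact set and may be
omitted. So every sequence $u^{[t_n]}$ has a subsequence that converges to a critical
solution $U$ in the sense of (i)--(iii), and the lifespan of $U$ contains $[-1,1]$.
Applying this to a sequence of times along which an estimate in (a) or (b) degenerates
proves those estimates.

If $t_n$ tends to an end of $I$, then $|t_n|\to\infty$ or $\lambda(t_n)\to0$. In either
case $g_n:=g_{t_n,x(t_n),\lambda(t_n)}\to\infty$. By (ii),
$\|L_{t_n}u-g_n^{-1}L_0U\|_Z\to0$. Hence $L_{t_n}u\wto0$, which is (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:enemies}]
Let $u$ be critical. Suppose first that $s<1$, and let
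$D(t)=\operatorname{dist}(t,\partial I)\in(0,\infty]$. If $D/\lambda^2$ is bounded, then
$u$ or its time reversal is of type I. Otherwise we use the doubling argument of
\cite{PQS}. Given $n$, choose $t$ with $D(t)>2n\lambda(t)^2$. If some $t'$ satisfies
$|t'-t|\leq n\lambda(t)^2$ and $\lambda(t')^2<\frac12\lambda(t)^2$, replace $t$ by $t'$
and repeat. The times stay in a compact subset of $I$, so the process stops at some
$t_n$. A limit of $u^{[t_n]}$ has $\lambda^2\geq\frac12$ throughout its lifespan. It is
therefore global and, after rescaling, of type III or IV.

Now let $s>1$, and suppose that all critical solutions are global. Then
$\lambda(t)^2=o(|t|)$ as $|t|\to\infty$. Otherwise there would be times with
$\lambda(t_n)^2\gtrsim|t_n|\to\infty$, and the scale of $u^{[t_n]}$ at the bounded time
$-t_n/\lambda(t_n)^2$ would tend to zero. This is incompatible with convergence to a
global solution. So $\lambda(t)^2-|t|/n$ attains its maximum at some $t_n$, and
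$\lambda(t)^2\leq2\lambda(t_n)^2$ for $|t-t_n|\leq n\lambda(t_n)^2$. After rescaling, a
limit of $u^{[t_n]}$ is of type II.
\end{proof}

\section{The finite-time blowup solution}

\begin{theorem}[Absence of finite-time blowup]\label{T:I}
Scenario I does not occur.
\end{theorem}

\begin{proof}
By conservation of mass, it suffices to show that $\|u(t)\|_2\to0$ as $t\to T$.

If $s>1$, then $d\geq3$ and we argue as in \cite[Section~5]{KV}. Use \eqref{nowaste},
the endpoint Strichartz inequality, and Lemma~\ref{L:NL} with $m_1=\frac{2d}{d-2}$ and
$m_2=q_c$. For $1<\sigma\leq s$, these give
\[
\|u(t)\|_{\dot H^{\sigma-1}_x}\lesssim(T-t)^{1/2}
\|u\|_{L^\infty_t\dot H^\sigma_x([t,T)\times\R^d)}.
\]
For $\sigma=1$ the same bound follows from the H\"older and Sobolev inequalities.
Iterating and interpolating, we get $u\in L^\infty_t\dot H^1_x$ near $T$, and then
$\|u(t)\|_2\to0$.

If $s<1$, then $p+2>q_c$ and there is an admissible pair $(a,p+2)$. Define $\alpha$ by
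$\frac2\alpha=\frac2a-s$; equivalently, $\frac{p+2}\alpha=1-s$. For small $\tau$, the
scattering size on $[T-2\tau,T-\tau]$ is $O(1)$. By Lemma~\ref{L:apriori} and the
Strichartz and Sobolev inequalities, $\|u\|_{L^\alpha_tL^{p+2}_x}\lesssim1$ there.
H\"older's inequality gives $\|F(u)\|_{L^{a'}_tL^{(p+2)'}_x}\lesssim\tau^{s/2}$ on this
interval. Summing dyadically in \eqref{nowaste} yields $\|u(t)\|_2\lesssim(T-t)^{s/2}$.
\end{proof}

\section{Additional decay}

In this section and the next, $u$ is of type II. Thus $d\geq3$ and
$2^*:=\frac{2d}{d-2}<q_c$. By \eqref{nowaste}, \eqref{disp}, and Bernstein's inequality,
\begin{equation}\label{single}
\|u_N\|_{L^\infty_tL^m_x}\lesssim N^{\frac dn-\frac dm-2}\|P_NF(u)\|_{L^\infty_tL^n_x},
\qquad m>2^*,\quad1\leq n\leq m'.
\end{equation}
Let $P$ be $P_N$ or $P_{\leq N}$, and let $1\leq n\leq2$. Pairing the two formulae in
\eqref{nowaste} gives the double Duhamel bound
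\begin{equation}\label{double}
\|Pu(t_0)\|_2^2\lesssim\iint_{\tau<t_0<t}
\min\bigl\{N^2,\tfrac1{t-\tau}\bigr\}^{\frac dn-\frac d2}
\|PF(u(t))\|_n\|PF(u(\tau))\|_n\,dt\,d\tau.
\end{equation}
(For $P_{\leq N}$, first insert $P_{>\eps}$ and then let $\eps\to0$.)

\begin{lemma}[Breach of scaling]\label{L:breach}
We have $u\in L^\infty_tL^a_x$ for all $a<q_c$ close to $q_c$.
\end{lemma}

\begin{proof}
Write $\sigma(m)=\frac dm-\frac2p$. Take $m\in(2^*,q_c)$ close to $2^*$, and define
$b\in(2,2^*)$ by $\frac1b=\frac1{m'}-\frac2d$. For $N>0$, let
\[
c(N)=\sup_{M\leq N\text{ dyadic}}M^{\sigma(m)}\|u_M\|_{L^\infty_tL^m_x}.
\]
By Theorem~\ref{T:reduct}(b) and interpolation between $L^2_x$ and $L^{q_c}_x$, we have
$c(N)\to0$ as $N\to0$.

Let $g=\sum_{M\leq N_0}u_M$. Lemma~\ref{L:refined} gives
$\|g\|_{q_c}\lesssim c(N_0)^{1-\theta}$. Interpolation between $L^m_x$ and $L^2_x$ gives
$M^{\sigma(b)}\|g_M\|_b\lesssim c(N_0)^{1-\vartheta}$, where $\vartheta\to0$ as
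$m\to2^*$. Fix $m$ so that $2\delta:=p(1-\theta)-\vartheta>0$. By Lemma~\ref{L:NL} and
H\"older's inequality,
\[
\|P_NF(g)\|_{m'}\lesssim c(N_0)^{1+2\delta}N^{-\sigma(b)},\qquad
\|F(u)-F(g)\|_{m'}\lesssim\|u-g\|_b\lesssim N_0^{-\sigma(b)}.
\]
Thus \eqref{single} with $n=m'$ yields
\[
c(N)\leq Cc(N_0)^{1+2\delta}+C(N/N_0)^{\sigma(b)}\qquad(N\leq N_0).
\]
Let $\eps=(2C)^{-1/\delta}$, take $N_1$ so small that $c(N_1)\leq\eps$, and write
$\eps=N_1^\gamma$. Decreasing $N_1$, we can ensure that
$0<\gamma(1+2\delta)\leq\delta\sigma(b)$. With $N_{j+1}=N_j^{1+\delta}$, induction gives
$c(N_j)\leq N_j^\gamma$. Hence $c(N)\lesssim\min\{1,N^{\gamma/(1+\delta)}\}$. For
$m\leq a<q_c$ we have $\|u_N\|_a\lesssim N^{-\sigma(a)}c(N)$, which is summable when $a$
is close to $q_c$.
\end{proof}

\begin{proposition}[Additional decay]\label{P:decay}
If $d\geq5$, then $u\in L^\infty_tL^2_x$. If $d=3,4$, then $u\in L^\infty_tL^a_x$ for
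some $a<p+1$, and so $F(u)\in L^\infty_tL^1_x$. If $d=3$, one may take $a=4$.
\end{proposition}

\begin{proof}
Take $a<q_c$ close to $q_c$, and let $\delta=\frac{dp}a-2>0$. If $d\geq5$, put $m=2$ and
use \eqref{double} with $\frac1n=\frac12+\frac pa<1$. If $d=3,4$, define $m\in(2^*,q_c)$
by $1-\frac2m=\frac pa$ and use \eqref{single} with $n=m'$. In both cases
Lemmas~\ref{L:NL} and~\ref{L:breach} show that $x_N=\|u_N\|_{L^\infty_tL^m_x}$ obeys
$x_N\lesssim N^\delta(\cK x)_N$. The exponents $\sigma$ with
$\sup_NN^\sigma x_N<\infty$ form an interval. It contains $\sigma(m)\in(0,s]$, and it
contains $\sigma-\delta$ whenever it contains $\sigma\in(0,s]$. It therefore contains a
neighborhood of $0$, and so $u\in L^\infty_tL^m_x$. This settles $d\geq5$.

Let $d=3,4$ and $a_0=\inf\{a\geq2:u\in L^\infty_tL^a_x\}$. Letting $a\to q_c$ above shows
that $a_0\leq2^*$. As $p+1>\frac{d+2}{d-2}$, it follows that
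\[
\gamma:=d\min\bigl\{1,\tfrac{p+1}{a_0}\bigr\}-\tfrac{d+2}2\in\bigl(0,\tfrac{d-2}2\bigr].
\]
By \eqref{single}, $\|u_N\|_m\lesssim N^{\gamma'}$ with $(m,\gamma')$ arbitrarily close
to $(2^*,\gamma)$. Interpolating with $\|u_N\|_2\lesssim N^{-s}$ gives
\[
\tfrac d{a_0}\geq\tfrac{d-2}2+\tfrac\gamma{\gamma+s}.
\]
If $a_0\geq p+1$, this implies $\gamma>(p+1)\frac\gamma{\gamma+s}$. That is impossible,
since $\gamma+s<d-1<p+1$. So $a_0<p+1<q_c$ and $\gamma=\frac{d-2}2$. When $d=3$, we
obtain $\frac3{a_0}>\frac12+\frac14$.
\end{proof}

\section{The global energy-supercritical solution}

Let $n=1$ if $d=3,4$. If $d\geq5$, fix $n>1$ slightly smaller than $\frac{2d}{d+4}$. In
all cases $2<(p+1)n<q_c$. Put
\[
H(t):=\|F(u(t))\|_n,\qquad\kappa:=\tfrac12\bigl(\tfrac dn-\tfrac d2\bigr),\qquad
m_0:=\tfrac{2(d+1)}{d-1}.
\]
By Proposition~\ref{P:decay}, $H$ is bounded. We have $\kappa=\frac34$ for $d=3$,
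$\kappa=1$ for $d=4$, and $\kappa>1$ for $d\geq5$.

We recall the interaction Morawetz inequality with forcing; see \cite{CKSTT} and
\cite[Section~5]{Visan}. Let $d\geq3$, $iv_t+\Delta v=G$, $j=2\Im(\bar v\nabla v)$, and
$\cA=\iint|v(y)|^2\frac{x-y}{|x-y|}\cdot j(x)\,dx\,dy$. Then
\begin{equation}\label{IM}
\begin{aligned}
\cA'\geq{}&c\bigl\||\nabla|^{\frac{3-d}2}|v|^2\bigr\|_2^2
+2\iint\Im(G\bar v)(y)\,\tfrac{x-y}{|x-y|}\cdot j(x)\,dx\,dy\\
&+2\iint|v(y)|^2\,\tfrac{x-y}{|x-y|}\cdot\Re(\bar G\nabla v-\bar v\nabla G)(x)\,dx\,dy.
\end{aligned}
\end{equation}
Moreover, by \cite[Lemma~5.6]{Visan} and interpolation (see \cite[Section~8]{KV}),
\begin{equation}\label{IM2}
\|v\|_{m_0}^{d+1}\lesssim\bigl\||\nabla|^{\frac{3-d}2}|v|^2\bigr\|_2^2\,
\|\nabla v\|_2^{d-3}.
\end{equation}

\begin{lemma}[Morawetz inequality modulo a free wave]\label{L:IM}
Let $d=3,4$, $T\geq1$, and $0<N\leq1$. Put $z=e^{it\Delta}P_{\leq N}u(0)$ and $v=u-z$. If
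$\int_0^T\|z(t)\|_\infty H(t)\,dt\lesssim N^{-2s}$, then
\[
\sup_{0\leq t\leq T}\|v(t)\|_2\lesssim N^{-s}\quad\text{and}\quad
\int_0^T\|v(t)\|_{m_0}^{d+1}\,dt\lesssim N^{1-4s-(d-3)(s-1)}.
\]
\end{lemma}

\begin{proof}
We have $iv_t+\Delta v=F:=F(u)$ and $v(0)\in H^s_x$. On $[0,T]$, $u$ lies in $L^m_{t,x}$
for $p+1\leq m\leq q$. This range contains $(p+1)r'$ and $pr'$. Hence
$F\in L^{r'}_{t,x}$ and $v\in L^r_{t,x}$. Since $v\in X$ and $s>1$, also
$\nabla v\in L^r_{t,x}$. As $\nabla z$ is bounded, $\nabla F\in L^{r'}_{t,x}$. Thus
\eqref{mass} and \eqref{IM} apply. Their source terms are
\begin{gather*}
\Im(F\bar v)=-\Im(F\bar z),\\
\Re(\bar F\nabla v-\bar v\nabla F)
=-\tfrac p{p+2}\nabla|u|^{p+2}+\nabla\Re(\bar zF)-2\Re(\bar F\nabla z).
\end{gather*}
By \eqref{mass}, $\|v\|_2\lesssim N^{-s}$. Interpolating with $\Hs$ gives
$\|\nabla v\|_2\lesssim N^{1-s}$, and so $|\cA|\lesssim N^{1-4s}$.

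In \eqref{IM}, integrate the two gradient terms by parts. The one containing $|u|^{p+2}$
is nonnegative. For the other, Hardy's inequality gives
$\int|v(y)|^2|x-y|^{-1}\,dy\lesssim\|v\|_2\|\nabla v\|_2$. Since
$\|\nabla z\|_\infty\lesssim N\|z\|_\infty$, all terms containing $z$ are
\[
O\bigl((\|v\|_2\|\nabla v\|_2+N\|v\|_2^2)\|z\|_\infty H\bigr)
=O\bigl(N^{1-2s}\|z\|_\infty H\bigr).
\]
Now integrate in time and use \eqref{IM2}.
\end{proof}

\begin{proposition}[Decay on average]\label{P:avg}
There is $\gamma>0$ with $\kappa+\gamma>1$ such that
\begin{equation}\label{avg}
\int_JH(t)\,dt\lesssim|J|^{1-\gamma}\quad\text{for all intervals $J$ with }|J|\geq1.
\end{equation}
\end{proposition}

\begin{proof}
For small $\vartheta>0$, H\"older's inequality gives
\begin{equation}\label{holder}
\|f\|_{(p+1)n}^{p+1}\lesssim\|f\|_{m_0}^\vartheta\|f\|_{L^2\cap L^{q_c}}^{p+1-\vartheta}.
\end{equation}
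If $d\geq5$, then $u\in L^\infty_tH^1_x$. So \eqref{IM} and \eqref{IM2} with $v=u$ give
$u\in L^{d+1}_tL^{m_0}_x(\R\times\R^d)$, and the claim follows from \eqref{holder}.

Let $d=3,4$. All our bounds are invariant under time translation, so take $J=[0,T]$.
With $z$ and $v$ as in Lemma~\ref{L:IM}, the second formula in \eqref{nowaste} and
\eqref{disp} give
\begin{equation}\label{zdecay}
\|z(t)\|_\infty\lesssim\int_{-\infty}^0\langle t-\tau\rangle^{-d/2}H(\tau)\,d\tau
\qquad(t\geq0),
\end{equation}
uniformly in $N\leq1$. Let $a$ be as in Proposition~\ref{P:decay}. Treating the sets
$|u|\leq2|z|$ and $|u|>2|z|$ separately, we get
\begin{equation}\label{split}
H(t)\lesssim\|z(t)\|_\infty^{p+1-a}+\|v(t)\|_{p+1}^{p+1}.
\end{equation}

If $d=4$, then $\|z(t)\|_\infty\lesssim\langle t\rangle^{-1}$, so Lemma~\ref{L:IM}
applies with $N=T^{-\eps}$ for any $\eps>0$. By \eqref{holder}, the average of
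$\|v\|_{p+1}^{p+1}$ over $[0,T]$ is $O(T^{C\eps-\vartheta/5})$. For small $\eps$,
\eqref{split} gives \eqref{avg} with some $\gamma>0$.

If $d=3$, suppose that \eqref{avg} holds with some $0\leq\gamma<\frac14$; it does for
$\gamma=0$. Dyadic decomposition in \eqref{zdecay} gives
\[
\|z(t)\|_\infty\lesssim\langle t\rangle^{-\frac12-\gamma},\qquad
\int_0^T\|z\|_\infty H\,dt\lesssim T^{\frac12-2\gamma}.
\]
Apply Lemma~\ref{L:IM} with $N=T^{-(1-4\gamma)/(4s)}$. Since $s<\frac32$,
\[
\frac1T\int_0^T\|v\|_4^4\,dt\lesssim T^{-1+(1-4\gamma)(1-\frac1{4s})}
\leq T^{-\frac16-\frac{10}3\gamma}.
\]
As $p>4$, interpolation between $L^4_x$ and $L^{q_c}_x$ gives
$\|v\|_{p+1}^{p+1}\lesssim\|v\|_4^{4\beta}$ with
$\beta=\frac{p-2}{3p-8}\in(\frac13,\frac12)$. The first term in \eqref{split} is
$O(\langle t\rangle^{-1/2})$, because $a=4$. By Jensen's inequality, \eqref{avg} holds
with $\gamma+\frac1{18}$ in place of $\gamma$. After five steps we reach
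$\gamma=\frac5{18}>\frac14$.
\end{proof}

\begin{theorem}[Absence of global energy-supercritical solutions]\label{T:II}
Scenario II does not occur.
\end{theorem}

\begin{proof}
For $\tau<t_0<t$ we have
$\langle t-\tau\rangle^2\geq\langle t-t_0\rangle\langle t_0-\tau\rangle$. So
\eqref{double} gives
\[
\|P_{\leq N}u(t_0)\|_2\lesssim_N\int_\R\langle t\rangle^{-\kappa}H(t_0+t)\,dt.
\]
By Proposition~\ref{P:avg}, the region $|t|\geq R\geq1$ contributes
$O(R^{1-\kappa-\gamma})$, uniformly in $t_0$. Thus $u\in L^\infty_tL^2_x$, and its mass
is conserved. The contribution of $|t|\leq R$ has average $O(RT^{-\gamma})$ over
$t_0\in[0,T]$. Hence $\inf_{t_0}\|P_{\leq N}u(t_0)\|_2=0$. It follows that
$\|u(0)\|_2\lesssim N^{-s}$ for every $N$, so $u=0$.
\end{proof}

\section{Additional regularity}

From now on $0<s<1$. The goal of this section is the following result.

\begin{theorem}[Finite energy]\label{T:reg}
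Let $u$ be of type III or IV. Then $\nabla u\in L^\infty_tL^2_x$,
$\nabla u\in L^r_{t,x}$ locally in time, and
$\|P_{>K}\nabla u\|_{L^\infty_tL^2_x}\to0$ as $K\to\infty$.
\end{theorem}

Fix a smooth function $\Pi$ on $\R$ that equals $0$ on $(-\infty,1]$ and $1$ on
$[2,\infty)$. Let $D_1=-i\partial_1$, and let $k_t$ be the one-dimensional kernel of
$e^{it\partial_1^2}\Pi(D_1)$. For $t\geq0$, $y\leq t$, and $\xi\geq1$, the phase
$y\xi-t\xi^2$ has derivative of size $\gtrsim|y|+t\xi$. Repeated integration by parts
gives
\begin{equation}\label{kernel}
|\partial_y^jk_t(y)|\lesssim_{j,m}(|y|+t)^{-m}\quad\text{for }
t\geq0,\ y\leq t,\ |y|+t\geq\tfrac14.
\end{equation}
For $J=[t_1,t_2]\subset(0,\infty)$ and $c\in\R$, put
\[
\ell(J):=(t_1^{-1}-t_2^{-1})^{1/2},\qquad\Omega(J,c):=\{(t,x):t\in J,\ x_1>ct\}.
\]
The interval $J$ is the union of four intervals $J'$ with $\ell(J')=\frac12\ell(J)$,
which we call its \emph{children}.

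The next estimate uses the solution at both ends of the time interval, as do the
weighted estimates of Kenig, Ponce, and Vega \cite{KPV}.

\begin{lemma}[Strichartz estimate in a wedge]\label{L:wedge}
There is a probability measure $\nu_J$ on $J$ with the following property. If
$w\in C_tL^2_x$ and $iw_t+\Delta w=G\in L^{r'}(J\times\R^d)$, then, uniformly in $J$ and
$c$,
\[
\|w\|_{L^r(\Omega(J,c+\ell(J)))}\lesssim\int\|w(t)\|_2\,d\nu_J(t)
+\|G\|_{L^{r'}(\Omega(J,c))}.
\]
\end{lemma}

\begin{proof}
The pseudoconformal transformation $w=t^{-d/2}e^{i|x|^2/4t}v(-\frac1t,\frac xt)$
preserves the linear equation and the three norms involved. It takes $J$ to an interval
of length $\ell(J)^2$, and wedges to half-spaces. After translating and rescaling, it
suffices to prove that if $iv_t+\Delta v=G$ on $[0,1]\times\R^d$, then
\[
\|v\|_{L^r(x_1>1)}\lesssim\|v(0)\|_2+\|v(1)\|_2+\|v\|_{L^1_tL^2_x}+\|G\|_{L^{r'}(x_1>0)}.
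\]
Subtracting the Duhamel integral of $1_{x_1>0}G$, we may assume that $G=0$ for $x_1>0$.

Let $\chi(x_1)$ be smooth, equal to $0$ for $x_1\leq0$ and to $1$ for $x_1\geq\frac14$.
Then $\chi v$ has forcing $G_1=2\partial_1(\chi'v)-\chi''v$, which is supported in
$0\leq x_1\leq\frac14$. Write $1=\Pi_0+\Pi_++\Pi_-$ with $\Pi_\pm=\Pi(\pm D_1)$. Since
$\|\Pi_0G_1\|_2\lesssim\|v\|_2$, the Strichartz inequality controls $\Pi_0(\chi v)$.

Next, $\Pi_-(\chi v)$ is the sum of the free evolution of its value at $t=0$ and
\[
f(t)=-i\int_0^te^{i(t-\tau)\Delta}\Pi_-G_1(\tau)\,d\tau.
\]
The kernel in the $x_1$ variable is $k_{t-\tau}(-y)$, and the flow in the other
variables is unitary. So \eqref{kernel} shows that $\Pi_-G_1$, $f$, and $\partial_1f$ are
$O(\|v\|_{L^1_tL^2_x})$ in $L^1_tL^2(x_1\geq\frac12)$. Hence $\chi(x_1-\frac12)f$ has zero
initial data and forcing of this size in $L^1_tL^2_x$. The Strichartz inequality then
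controls $f$ on $x_1>1$. The part $\Pi_+(\chi v)$ is treated in the same way, by
integrating backward from $t=1$.
\end{proof}

\begin{lemma}[Small potentials]\label{L:potential}
Let $w_h\in C_tL^2_x$ be a family indexed by a measure space with measure $\omega$, such
that $\int\|w_h\|^2_{L^r(J\times\R^d)}\,d\omega<\infty$. Suppose that
$|(i\partial_t+\Delta)w_h|\leq V_h|w_h|$ with $V_h\in L^{(d+2)/2}(J\times\R^d)$. There is
$\eta_1=\eta_1(d)>0$ such that if $\|V_h\|_{L^{(d+2)/2}(\Omega(J,c))}\leq\eta_1$ for all
$h$, then
\[
\int\|w_h\|^2_{L^r(\Omega(J,c+2\ell(J)))}\,d\omega\lesssim
B^2:=\sup_{t\in J}\int\|w_h(t)\|_2^2\,d\omega.
\]
\end{lemma}

\begin{proof}
For a subinterval $J_0\subset J$, let $\Phi(J_0)^2$ be the left side with $J_0$ in place
of $J$. Apply Lemma~\ref{L:wedge} on $J_0$, with $c+\ell(J_0)$ in place of $c$. By the
H\"older and Minkowski inequalities,
$\Phi(J_0)\leq CB+C\eta_1\sum_{J'}\Phi(J')$, where $J'$ runs over the children of $J_0$.
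As $\sup_{J_0}\Phi(J_0)<\infty$, the last term can be absorbed.
\end{proof}

We will apply this to $w_h=\delta_hu$ and $V_h=C(|u|^p+|u(\cdot+h)|^p)$.

\begin{lemma}[Spacetime bounds in a wedge]\label{L:exterior}
Let $u$ be a solution on $J$ with $\|u\|_{L^\infty_t\Hs}\leq E_c$ and
$\|u(t)\|_{L^{q_c}(x_1>ct)}\leq\eps$ for $t\in J$. If $\eps$ is small, then
\[
\|u\|_{L^q(\Omega(J,c+4\ell(J)))}\lesssim\eps^{1-\theta}.
\]
The threshold for $\eps$ and the constant are independent of $J$ and $c$.
\end{lemma}

\begin{proof}
Let $\mathcal Du=(\int_{h_1>0}|\delta_hu|^2\,d\omega)^{1/2}$. Average the identity
$u(x)=u(x+h)-\delta_hu(x)$ over $|h|<\rho$, $h_1>0$. On $\Omega(J,c)$ this gives
$|u|\lesssim\eps\rho^{-2/p}+\rho^s\mathcal Du$. Optimizing in $\rho$,
\begin{equation}\label{hedberg}
|u|\lesssim\eps^{1-\theta}(\mathcal Du)^\theta\quad\text{on }\Omega(J,c).
\end{equation}

For $J_0\subset J$, let $\Psi(J_0)=\|u\|_{L^q(\Omega(J_0,c+4\ell(J_0)))}$. Fix a small
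$\eta$, and suppose that $\Psi\leq\eta$ for the children of $J_0$. Then
$\|u\|_{L^q(\Omega(J_0,c+2\ell(J_0)))}\leq4\eta$. Translations with $h_1>0$ map this wedge
into itself. So Lemma~\ref{L:potential} applies to $(\delta_hu)_{h_1>0}$, the finiteness
hypothesis coming from \eqref{diff} and Lemma~\ref{L:apriori}. With Minkowski's
inequality, it gives $\|\mathcal Du\|_{L^r(\Omega(J_0,c+4\ell(J_0)))}\lesssim E_c$. By
\eqref{hedberg}, $\Psi(J_0)\leq C\eps^{1-\theta}\leq\eta$. Since $\Psi\leq\eta$ on all
sufficiently short subintervals of $J$, finitely many steps reach $J_0=J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:reg}]
Let $|h|\leq1$, $w=\delta_hu$, $G=\delta_hF(u)$, and $B=\|w\|_{L^\infty_tL^2_x}<\infty$.
Since $\lambda\geq1$, unit time intervals have scattering size at most $1$. On any
interval with scattering size at most $1$, the Strichartz inequality and a subdivision
give
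\begin{equation}\label{unit}
\|w\|_{L^r_{t,x}}\lesssim B,\qquad\|G\|_{L^{r'}_{t,x}}\lesssim\|u\|_{L^q_{t,x}}^pB.
\end{equation}
We will prove that
\begin{equation}\label{tight}
\|P_{>K}w\|_{L^\infty_tL^2_x}\leq o(1)\,B\quad\text{as }K\to\infty,
\text{ uniformly in }|h|\leq1.
\end{equation}
For one large $K$, this gives $B\leq2\|P_{\leq K}w\|_{L^\infty_tL^2_x}\lesssim|h|$. The
theorem then follows on dividing \eqref{unit} and \eqref{tight} by $|h|$ and letting
$h\to0$.

We use only the uniform properties in Theorem~\ref{T:reduct}. These are preserved by
translations, orthogonal changes of variables, and the map $u\mapsto\bar u(-t,-x)$. It
therefore suffices to assume $x(0)=0$ and to estimate $\Pi(D_1/K)w(0)$ in $L^2(x_1>0)$.
Let $\phi$ be a unit vector in $L^2_x$ supported in $x_1\geq0$, and let
$\psi=e^{it\Delta}\Pi(D_1/K)\phi$. Since $\delta_h:\Hs\to L^2_x$ is bounded,
\eqref{nowaste} gives
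\[
|\langle w(0),\psi(0)\rangle|\leq\int_0^\infty\!\!\int|G||\psi|\,dx\,dt.
\]
Given a small $\eps$, take $R\geq1$ from Theorem~\ref{T:reduct}(b), and let
$t_1=\lambda(0)^2/R\geq1/R$. We divide the integral into three regions, recalling that
$\|\psi\|_{L^r_{t,x}}\lesssim1$.

The region $t\leq t_1$ contributes $O(\eps^pB)$, by \eqref{unit}.

Next consider $t\geq t_1$ and $x_1>Kt$. Set $\tau_0=0$ and
$\tau_{j+1}=\tau_j+\lambda(\tau_j)^2$. By Theorem~\ref{T:reduct}(a) and
$\lambda\leq\lambda^2$,
\[
|x(t)|+\lambda(t)\lesssim\sum_{\tau_j\leq t}\lambda(\tau_j)^2\leq2t+\lambda(0)^2\leq3Rt.
\]
Thus $\|u(t)\|_{L^{q_c}(x_1>ct)}\leq\eps$ for $t\geq t_1$, with $c=CR^2$. Let
$J=[t_1,t_2]$. Then $\ell(J)\leq R$, and $|h|\leq Rt$ on $J$. Lemma~\ref{L:exterior} shows
that $V_h$ is $O(\eps^{p(1-\theta)})$ in $L^{(d+2)/2}(\Omega(J,c+5R))$.
Lemma~\ref{L:potential}, applied to the single function $w$, then gives
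$\|w\|_{L^r(\Omega(J,c+7R))}\lesssim B$. These bounds are uniform in $t_2$. For
$K\geq c+7R$, this region therefore contributes $O(\eps^{p(1-\theta)}B)$.

Finally consider $t\geq t_1$ and $x_1\leq Kt$. In the $x_1$ variable, $\psi$ is obtained
from $\phi$ by convolution with $Kk_{K^2t}(Ky)$. So \eqref{kernel} gives
$\|\psi(t)\|_{L^2(x_1\leq Kt)}\lesssim_m(K^2t)^{-m}$. Interpolate this with a Strichartz
bound whose time exponent is less than $r$. On the part of the region where
$j\leq Rt\leq j+1$, we get $\|\psi\|_{L^r_{t,x}}\lesssim(K^2j/R)^{-2}$. Using
\eqref{unit} and summing over $j\geq1$, this region contributes $O(R^2K^{-4}B)$. This
proves \eqref{tight}.
\end{proof}

By Theorem~\ref{T:reg}, $\nabla F(u)\in L^{r'}_{t,x}$ locally in time. Sobolev embedding
gives $u\in L^\infty_tL^{p+2}_x$. Also, $F(u)\in L^2_{t,x}$ locally in time. For
$d\leq2$, this follows from Sobolev embedding. For $d\geq3$, it follows from
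$q_c<2p+2<\frac{2(d+2)}{d-2}$, since the Strichartz bounds for $\nabla u$ control $u$ in
$L^{2(d+2)/(d-2)}_{t,x}$.

\section{The high-to-low frequency cascade}

\begin{theorem}[Absence of cascades]\label{T:III}
Scenario III does not occur.
\end{theorem}

\begin{proof}
The energy $E(u)=\int\frac12|\nabla u|^2+\frac1{p+2}|u|^{p+2}\,dx$ is finite. To see
that it is conserved, compute
\[
\tfrac d{dt}E(u_{\leq K})=\Re\bigl\langle F(u_{\leq K})-P_{\leq K}F(u),\
i\Delta u_{\leq K}-iP_{\leq K}F(u)\bigr\rangle.
\]
As $K\to\infty$, the first entry tends to zero in $L^2_{t,x}$ and its gradient tends to
zero in $L^{r'}_{t,x}$, locally in time. So the right side tends to zero in
$L^1_{\rm loc}$.

Let $\lambda(t_n)\to\infty$. By Theorem~\ref{T:reduct}(b),
\[
\|\nabla u(t_n)\|_2\lesssim(R/\lambda(t_n))^{1-s}+K^{1-s}\eps
+\|P_{>K}\nabla u\|_{L^\infty_tL^2_x}.
\]
Let $n\to\infty$, then $\eps\to0$, then $K\to\infty$. By Theorem~\ref{T:reg},
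$\nabla u(t_n)\to0$ in $L^2_x$. Interpolating with $\Hs$ gives $u(t_n)\to0$ in
$L^{p+2}_x$. Hence $E(u)=0$, and $u=0$.
\end{proof}

\section{The soliton}

\subsection{A convex weight adapted to a finite set}

\begin{lemma}[The weight]\label{L:weight}
Let $\ell>0$ and $x_1,\dots,x_n\in\R^d$. There is a smooth function $a:\R^d\to\R$, with
Fourier support in $|\xi|\leq1/\ell$, such that
\[
0\leq\nabla^2a\leq\mathrm{Id},\qquad|\nabla a|\lesssim\ell n^{1/d},\qquad
\Delta a\gtrsim1\ \text{ on }\ \bigcup_iB(x_i,\ell).
\]
The constants depend only on $d$.
\end{lemma}

\begin{proof}
By scaling, take $\ell=1$. Let $\mathcal B$ be the closed ball of volume $n$ centered at
the origin. Consider all families of functions $f_1,\dots,f_n\geq0$ with
$\sum f_i=1_{\mathcal B}$ and $\int f_i=1$. They form a convex, weak-$*$ compact set.
Choose a family whose barycenters $b_i=\int zf_i(z)\,dz$ minimize $\sum|x_i-b_i|^2$, and
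put $y_i=x_i-b_i$. By the first-order condition, this family maximizes
$\sum_i\int y_i\cdot z\,f_i(z)\,dz$ with the $y_i$ held fixed. In other words, it is an
optimal transport plan between $\mathcal B$ and $\{1,\dots,n\}$. Kantorovich duality
\cite{Villani} provides constants $c_i$ such that $f_i$ vanishes almost everywhere
outside
\[
C_i:=\{z\in\mathcal B:\ y_i\cdot z-c_i=\Lambda(z)\},\qquad
\Lambda(z):=\max_j(y_j\cdot z-c_j).
\]
Each $C_i$ is closed and convex, has volume at least $1$, and contains $b_i$. So it
contains a point $z_i$ with $|z_i-b_i|=\frac14$. Define
\[
a_0(x)=\max_{z\in\mathcal B}\bigl[x\cdot z-\tfrac12|z|^2-\Lambda(z)\bigr].
\]
This is the Legendre transform of a $1$-strongly convex function. Hence $a_0$ is convex,
$\nabla a_0$ is $1$-Lipschitz, and $\nabla a_0(x)\in\mathcal B$ is the maximizer.

We have $\Lambda(z)\geq y_i\cdot z-c_i$, with equality on $C_i$. It follows that
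$\nabla a_0(y_i+z)=z$ for $z\in C_i$. In particular, $\nabla a_0$ takes the values $b_i$
and $z_i$ at the points $x_i$ and $x_i+z_i-b_i$. Being $1$-Lipschitz, it has mean
oscillation $\gtrsim1$ on $B(x_i,1)$. Poincar\'e's inequality and convexity give
\[
1\lesssim\int_{B(x_i,1)}|\nabla^2a_0|\,dx\lesssim\int_{B(x_i,1)}\Delta a_0\,dx.
\]
To obtain $a$, convolve $a_0$ with a nonnegative Schwartz function of integral $1$ that
is positive for $|x|\leq2$ and has Fourier support in the unit ball.
\end{proof}

\subsection{The Morawetz argument}

\begin{theorem}[Absence of solitons]\label{T:IV}
Scenario IV does not occur.
\end{theorem}

\begin{proof}
By Theorem~\ref{T:reg}, $u$ is bounded in $\Hs\cap\dot H^1_x$. By
Theorem~\ref{T:reduct}(a) and H\"older's inequality, there is $R_0$ such that
\begin{equation}\label{conc}
\int_{B(x(t'),R_0)}|u(t)|^{p+2}\,dx\gtrsim1\quad\text{whenever }|t-t'|\leq1.
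\end{equation}

\emph{The case $d\geq2$.} Let $b$ be a smooth real weight with bounded derivatives of
positive order. Put
\[
\cA_b[v]=2\Im\int\bar v\,\nabla b\cdot\nabla v\,dx,\qquad
\Gamma_b=2\nabla b\cdot\nabla+\Delta b.
\]
If $iv_t+\Delta v=G$, the Morawetz identity reads
\begin{equation}\label{mor}
\tfrac d{dt}\cA_b[v]=\int4\nabla^2b(\nabla v,\nabla\bar v)-\Delta^2b\,|v|^2
+2\Re(\bar G\,\Gamma_bv)\,dx.
\end{equation}

Fix a large dyadic $\ell\geq R_0$ and an integer $T\geq1$. Let $a$ be the weight that
Lemma~\ref{L:weight} gives for the points $x(1),\dots,x(T)$. Choose a dyadic
$\rho\geq\ell$ with $\rho\sim\ell T^{1/d}$. Write $a=\sum_ka_k$, where $k$ runs over the
dyadic numbers in $[1/\rho,1/\ell]$, $a_k=P_ka$ for $k>1/\rho$, and
$a_{1/\rho}=P_{\leq1/\rho}a$. Then $|\nabla^ja_k|\lesssim_jk^{j-2}$ for $j\geq1$. Define
\[
\cA(t):=\sum_k\cA_{a_k}[u_{>k}(t)].
\]
Since $\|u_{>k}\|_2\lesssim k^{-s}$, we have
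$|\cA|\lesssim\sum_kk^{-1-s}\lesssim\rho^{1+s}$.

We apply \eqref{mor} with $v=u_{>k}$ and $G=P_{>k}F(u)$, and sum each of its three terms
over $k$. As $\|\nabla u_{\leq k}\|_2\lesssim k^{1-s}$ and $a$ is convex,
\[
\sum_k\int\nabla^2a_k(\nabla u_{>k},\nabla\bar u_{>k})\,dx
=\int\nabla^2a(\nabla u,\nabla\bar u)\,dx+O(\ell^{s-1})\geq-C\ell^{s-1}.
\]
The second terms sum to $O(\sum_kk^{2-2s})=O(\ell^{2s-2})$. For the third terms, note
that
\[
\Gamma_{a_k}-P_{>k}\Gamma_{a_k}P_{>k}=\Gamma_{a_k}P_{\leq k}+P_{\leq k}\Gamma_{a_k}P_{>k}.
\]
As $a_k$ has Fourier support in $|\xi|\leq2k$, this operator is unchanged when composed
on the right with $P_{\leq4k}$. So, with $\delta=\frac d{q_c}-\frac d{p+2}>0$,
Bernstein's inequality gives
\[
\|(\Gamma_{a_k}-P_{>k}\Gamma_{a_k}P_{>k})u\|_{p+2}\lesssim\|u_{\leq4k}\|_{p+2}
\lesssim k^\delta.
\]
Since $F(u)$ is bounded in $L^{(p+2)'}_x$, the third terms sum to
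\[
2\Re\int\overline{F(u)}\,\Gamma_au\,dx+O(\ell^{-\delta})
=\tfrac{2p}{p+2}\int\Delta a\,|u|^{p+2}\,dx+O(\ell^{-\delta}).
\]
By \eqref{conc} and Lemma~\ref{L:weight}, the last integral is $\gtrsim1$ for
$0\leq t\leq T$. All constants are independent of $\ell$ and $T$. Fixing $\ell$ large,
we get $\cA'\gtrsim1$ on $[0,T]$, and therefore
\[
T\lesssim\rho^{1+s}\lesssim_\ell T^{(1+s)/d}.
\]
This fails for large $T$, since $1+s<2\leq d$.

\emph{The case $d=1$.} Here $s<\frac12$, and we truncate the one-dimensional interaction
identity of \cite{CGT,PV}. The solution is bounded. The densities $\varrho=|u|^2$ and
$j=2\Im(\bar uu_x)$ satisfy $\varrho_x,j\in L^\infty_tL^2_x$ and
\[
\varrho_t=-j_x,\qquad
j_t=\varrho_{xxx}-\bigl(4|u_x|^2+\tfrac{2p}{p+2}|u|^{p+2}\bigr)_x.
\]
Fix an even $0\leq\chi\in C_c^\infty$ equal to $1$ on $[-2R_0,2R_0]$. Let $b$ be the odd
function with $b'(x)=\chi(x)-R^{-1}\chi(x/R)$. Both $b$ and one of its antiderivatives
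have compact support. Hence $b*\varrho$ is bounded and Lipschitz in time, with values in
every $H^m_x$. So $\cA=\int(b*\varrho)\,j\,dx$ is bounded, and
\[
\cA'=\iint b'(x-y)\Bigl[2\bigl|\bar u(y)u_x(x)+u(x)\bar u_x(y)\bigr|^2
+\tfrac{2p}{p+2}|u(y)|^2|u(x)|^{p+2}\Bigr]\,dx\,dy.
\]
The part $\chi$ of $b'$ contributes $\gtrsim1$, by \eqref{conc} and the boundedness of
$u$. The other part is at most a constant times
\[
R^{-1}\sup_x\int_{|y-x|\lesssim R}|u(y)|^2\,dy\lesssim R^{2s-1}\|u\|_{q_c}^2.
\]
For large $R$ we get $\cA'\gtrsim1$ at all times. This contradicts the boundedness of
$\cA$.
\end{proof}

Theorems~\ref{T:I}, \ref{T:II}, \ref{T:III}, and~\ref{T:IV} exclude every scenario in
Theorem~\ref{T:enemies}. Thus $E_c=\infty$, and Theorem~\ref{T:main} follows from
Corollary~\ref{C:crit}.

\end{document}
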